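\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\ol}{\overline}
\newcommand{\Di}{\Delta_\infty}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\F}{\mathcal F}

\begin{document}

\title[Aronsson's exponent and the infinity Poisson equation]
{\bf Aronsson's exponent and the infinity Poisson equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal interior regularity for the equation
\[
\Di u=f\quad\text{in }\Om\subset\R^2,
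\]
where $\Di$ is the infinity Laplacian. If $f$ is H\"older continuous, then every viscosity solution is of class $C^{1,1/3}$, with a bound depending only on the oscillation of $u$ and the norm of $f$. If $f$ is merely bounded and continuous, then every exponent below $1/3$ is attained, but $1/3$ itself need not be. The bound is new even for $f=0$, where it follows from a short topological argument.
\end{abstract}

\maketitle

\section{Introduction}

The operator
\[
\Di u=D^2u\,Du\cdot Du=\sum_{i,j=1}^n u_iu_ju_{ij}
\]
arose in Aronsson's work \cite{A1} on optimal Lipschitz extensions. Jensen \cite{J} proved that the Dirichlet problem for $\Di u=0$ has a unique viscosity solution, and Peres, Schramm, Sheffield and Wilson \cite{PSSW} obtained this solution from the tug-of-war game. A running payoff in the game produces a right-hand side in the equation. Gradient constraints involving $\Di$ were studied by Juutinen, Parviainen and Rossi \cite{JPR}.

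The subject of this paper is the regularity of viscosity solutions to the infinity Poisson equation
\begin{equation}\label{eq:main}
\Di u=f .
\end{equation}
Aronsson's infinity harmonic function $|x_1|^{4/3}-|x_2|^{4/3}$, see \cite{A2}, is of class $C^{1,1/3}$ and no better. Since \eqref{eq:main} has the same scaling as this example, the exponent $1/3$ is the natural conjecture for $f\ne0$ as well, see \cite{ART}, \cite{ATU}, \cite{WJ}.

For $f=0$ and $n=2$, Savin \cite{S} proved that solutions are $C^1$, and Evans and Savin \cite{ESa} that they are $C^{1,\alpha}$ for a small $\alpha$. Recently Xu \cite{X} reached $C^{1,1/3}$ by developing a theory of inverse mean curvature flow clusters; see also Brustad \cite{B}. He left open whether the $C^{1,1/3}$ norm obeys a universal estimate \cite[Remark 1.5(i)]{X}. For $n\ge3$, solutions are everywhere differentiable by Evans and Smart \cite{ESm}, and a $C^{1,\alpha}$ estimate with an unspecified exponent is given in the preprint \cite{O}. Less is known when $f\neq0$. Lindgren \cite{L} proved differentiability for $f\in C^1$, and Koch, Zhang and Zhou \cite{KZZ} obtained Sobolev estimates in the plane for nonvanishing $f$.

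Our main result, Theorem \ref{thm:main} below, says that for $n=2$ and any $\beta>0$, every solution of \eqref{eq:main} in $B_1$ satisfies
\begin{equation}\label{eq:intro}
\|Du\|_{C^{0,1/3}(B_{1/2})}\le C(\beta)\Big(\osc_{B_1}u+\|f\|_{C^{0,\beta}(B_1)}^{1/3}\Big).
\end{equation}
No sign condition on $f$ is needed. In particular, Xu's question has a positive answer. For bounded $f$ we get the same estimate with any exponent below $1/3$. Example \ref{ex:fail} shows that the endpoint fails for some continuous $f$, so the conjecture for bounded right-hand sides is false in every dimension $n\ge2$. As an application, the optimal regularity holds also for the equation of tug-of-war with a H\"older running payoff, see Theorem \ref{thm:app}.

We use none of the $C^1$ results quoted above. The proof in \cite{X} rests on a heat equation that is special to $f=0$. Instead, we compare $u$ with a large Aronsson function that has the same value and gradient at a given point, and then rotate that function by half a turn. The rotation exchanges two boundary arcs, and a winding number argument shows that $u$ must stay between the members of the family. This gives the case $f=0$ in about a page. The use of planar sign components together with the maximum principle goes back to Rad\'o \cite{R}, and it was brought to the infinity Laplacian by Savin \cite{S}.

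Passing to variable $f$ cannot be done by a plain perturbation, because there is no room in the exponent. We need two estimates that lose no constant from one scale to the next. Near critical points we prove an analogue of the Schwarz lemma. Away from them we use a maximum principle for the four vertices of a parallelogram. The latter is in the spirit of Ishii and Lions \cite{IL} and of the three-point estimate in \cite{O}.

All three arguments are two-dimensional. We have not been able to prove $C^{1,1/3}$ regularity for $n\ge3$, where it remains open even for $f=0$.

\tableofcontents

\section{Preliminaries}

\subsection{Viscosity solutions and comparison}

From now on $n=2$, and $B_r=B_r(0)$. The letters $C$ and $c$ denote positive constants that depend at most on the H\"older exponents in the statement at hand.

\begin{definition}
A continuous function $u$ satisfies $\Di u\ge f$ \emph{in the viscosity sense} if $\Di\psi(x)\ge f(x)$ whenever $\psi\in C^2$ touches $u$ from above at $x$. The inequality $\Di u\le f$ is defined by touching from below, and $u$ is a \emph{viscosity solution} of \eqref{eq:main} if both hold.
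\end{definition}

All equations and inequalities for $\Di$ are meant in this sense. If $u$ solves \eqref{eq:main}, then $u(rx)/(\Lambda r^{4/3})$ solves it with right-hand side $f(rx)/\Lambda^3$.

We recall some standard facts, see \cite{J}, \cite{LW}, \cite{L}. Let $O$ be open and bounded, and let $a_1\ge a_2$ be constants. If $u,v\in C(\ol O)$ satisfy $\Di u\ge a_1$ and $\Di v\le a_2$ in $O$, and $u\le v$ on $\partial O$, then $u\le v$ in $O$. The Dirichlet problem with a constant right-hand side and continuous boundary values is solvable. Finally, if $u\in C(\ol B_R)$ and $|\Di u|\le N$, then comparison with radial functions gives
\begin{equation}\label{eq:lip}
\osc_{B_R}u+R\Lip(u,B_{7R/8})\le C\big(\osc_{\partial B_R}u+N^{1/3}R^{4/3}\big).
\end{equation}

\subsection{Stability with respect to the right-hand side}

\begin{lemma}\label{lem:stab}
Let $u\in C(\ol B_1)$, $|u|\le1$, and $|\Di u-a|\le\eta$, where $|a|\le1$ and $0<\eta\le1$. If $\Di v=a$ in $B_1$ and $v=u$ on $\partial B_1$, then $|u-v|\le C\eta^{1/10}$.
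\end{lemma}

\begin{proof}
By \eqref{eq:lip} we may assume that $\eta$ is small. Suppose first that $a=0$, and let $\eps=(8\eta)^{1/5}$. Let $\zeta$ solve Jensen's equation $\min\{\Di\zeta,|D\zeta|-\eps\}=0$ with $\zeta=v$ on $\partial B_1$. By the patching theorem in \cite[Section 2.2]{JPR}, $\zeta\le v$, we have $\zeta=v$ where $|Dv|\ge\eps$, and on a component $O$ of $\{|Dv|<\eps\}$,
\[
\zeta(x)=\sup_{y\in\partial O}\big(v(y)-\eps\,d_O(x,y)\big),
\]
where $d_O$ is the interior distance. Taking $y$ nearest to $x$ shows that $v-\zeta\le2\eps$. The function $\tilde\zeta=\zeta+\eps\zeta^2/2$ thus satisfies $|\tilde\zeta-v|\le4\eps$ and $\Di\tilde\zeta\ge\eps^5/4>\eta$. By comparison $\tilde\zeta-4\eps\le u$, so $v-u\le8\eps$. By symmetry, $|u-v|\le C\eta^{1/5}$.

If $|a|\le2\sqrt\eta$, this puts both $u$ and $v$ within $C\eta^{1/10}$ of the same infinity harmonic function. If $|a|>2\sqrt\eta$, comparison of $u$ with $(1\pm2\eta/|a|)^{1/3}v$ gives $|u-v|\le C\sqrt\eta$.
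\end{proof}

\subsection{Aronsson's functions}

Let $\phi(s)=\frac14|3s|^{4/3}$, so that $\phi'^2\phi''=1$ for $s\ne0$. Write $e_\theta=(\cos\theta,\sin\theta)$ and $e_\theta^\perp=e_{\theta+\pi/2}$. Let $|a|\le a_0$, where $a_0$ is a small absolute constant fixed in Lemma \ref{lem:K}. For $z=(b,\theta)$ with $b\ge1/2$ we set
\[
U_z(x)=b\,\phi(x\cdot e_\theta)-\tilde b\,\phi(x\cdot e_\theta^\perp),\qquad \tilde b=(b^3-a)^{1/3}.
\]
Then $\Di U_z=a$. This is classical off the two axes. On the line $x\cdot e_\theta=0$ no test function touches from above, and one that touches from below has $\Di\psi\le-\tilde b^3\le a$. The other axis is similar, and at the origin there are no test functions.

The gradient $DU_z$ is a homeomorphism of the plane with inverse
\[
X_z(p)=\frac{(p\cdot e_\theta)^3}{3b^3}\,e_\theta-\frac{(p\cdot e_\theta^\perp)^3}{3\tilde b^3}\,e_\theta^\perp .
\]
Hence the solution
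\[
V_{z,q}(x)=U_z(x+X_z(q))-U_z(X_z(q))
\]
satisfies $V_{z,q}(0)=0$ and $DV_{z,q}(0)=q$. It is $\pi$-periodic in $\theta$. Since $\phi'$ is $\frac13$-H\"older continuous,
\begin{equation}\label{eq:V}
|DV_{z,q}-DU_z|\le C|q|,\qquad |V_{z,q}(x)-q\cdot x|\le Cb|x|^{4/3}.
\end{equation}

\section{Infinity harmonic functions. A topological approach}

In this section $D$ is a closed Jordan domain with piecewise $C^1$ boundary. Two points are \emph{joined in} a set if a path in that set and in $D$ connects them.

\begin{lemma}\label{lem:twist}
Let $A,B\in\partial D$. Let $w_\tau\in C(D)$ and the interior points $x_\tau^\pm$ depend continuously on $\tau\in S^1$. Suppose that $w_\tau>0$ at $x^+_\tau$ and $A$, that $w_\tau<0$ at $x^-_\tau$ and $B$, and that for every $\tau$:
\begin{enumerate}
\item $x_\tau^+$ is joined to $\partial D$ in $\{w_\tau>0\}$, and $x_\tau^-$ is joined to $\partial D$ in $\{w_\tau<0\}$;
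\item $x_\tau^+$ is joined to $A$ in $\{w_\tau>0\}$, or $x_\tau^-$ is joined to $B$ in $\{w_\tau<0\}$.
\end{enumerate}
Then the loop $\tau\mapsto x_\tau^+-x_\tau^-$ has winding number zero about the origin.
\end{lemma}

\begin{proof}
A closed curve in $D$ has winding number zero about any point of $\partial D$ that it misses. Thus there are continuous branches of $\arg(x-B)$ on $D\setminus\{B\}$ and of $\arg(A-y)$ on $D\setminus\{A\}$. We choose them to agree for $x=A$, $y=B$.

Suppose a path $\gamma^-$ joins $x_\tau^-$ to $B$ in $\{w_\tau<0\}$. Continue $\arg(x_\tau^+-\gamma^-(t))$ backwards from its chosen value at $B$. This gives an argument $\Theta^-(\tau)$ of $x_\tau^+-x_\tau^-$. It does not depend on the path, because by (1) a closed curve in $\{w_\tau<0\}$ has the same winding number about $x_\tau^+$ as about a point of $\partial D$. Hence $\Theta^-$ is continuous on the open set of those $\tau$ for which it is defined. In the same way, a path $\gamma^+$ from $x_\tau^+$ to $A$ defines $\Theta^+(\tau)$.

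If both paths exist, then $(s,t)\mapsto\gamma^+(s)-\gamma^-(t)$ does not vanish on the square, so it has a continuous argument there. This shows that $\Theta^+=\Theta^-$. By (2), $x_\tau^+-x_\tau^-$ has a continuous argument on all of $S^1$.
\end{proof}

\begin{definition}
Let $\ell>0$. A Lipschitz function $w$ on $D$ is \emph{$\ell$-alternating} if $\partial D$ consists of four arcs, called caps, on which in turn $w>\ell$, $w<-\ell$, $w>\ell$, $w<-\ell$, and of four arcs between the caps, along each of which $w$ is monotone with slope bounded away from zero.
\end{definition}

This property survives perturbations that are small in the Lipschitz norm. We fix points $A_1,A_2$ in the two positive caps and $B_1,B_2$ in the two negative caps.

Suppose that $w=v-V$ is $\ell$-alternating, where $\Di v=\Di V=a$, and let $|t|\le\ell$. By comparison, each component of $\{w>t\}$ and of $\{w<t\}$ meets $\partial D$. Therefore
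\begin{equation}\label{eq:join}
\begin{split}
&\text{each point of $\{w>t\}$ is joined in that set to $A_1$ or $A_2$,}\\
&\text{each point of $\{w<t\}$ is joined in that set to $B_1$ or $B_2$.}
\end{split}
\end{equation}
The next lemma says that a critical point of $w$ lies at the saddle level.

\begin{lemma}\label{lem:saddle}
Let $\Di v=a$, let $v$ be differentiable at the interior point $0$ of $D$, and let $v(0)=0$, $q=Dv(0)$. If $w=v-V_{z,q}$ is $\ell$-alternating, then $A_1,A_2$ are not joined in $\{w>0\}$, and $B_1,B_2$ are not joined in $\{w<0\}$.
\end{lemma}

\begin{proof}
Suppose that a path joins $B_1$ to $B_2$ in $\{w<0\}$; the other case is symmetric. For $\tau\in S^1$ let $w_\tau=v-V_{z,q-\rho\tau}$. We fix $\rho>0$ so small that each $w_\tau$ is $\ell$-alternating and negative on the path.

Since $w_\tau(0)=0$ and $Dw_\tau(0)=\rho\tau$, there is $r>0$ such that $w_\tau(r\tau)>0>w_\tau(-r\tau)$ for all $\tau$. By \eqref{eq:join}, the point $-r\tau$ is joined in $\{w_\tau<0\}$ to $B_1$ or $B_2$, and hence to $B_1$. Lemma \ref{lem:twist} now says that the loop $2r\tau$ has winding number zero, which is false.
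\end{proof}

\begin{theorem}\label{thm:harm}
There is an absolute constant $C$ such that every bounded infinity harmonic function $v$ in $B_1\subset\R^2$ satisfies
\[
\|Dv\|_{C^{0,1/3}(B_{1/2})}\le C\osc_{B_1}v .
\]
\end{theorem}

\begin{proof}
Assume that $v$ is $1$-Lipschitz on $D=\ol B_1$, that it is differentiable at $0$, and that $v(0)=0$. Write $q=Dv(0)$. We show that
\begin{equation}\label{eq:point}
|v(x)-q\cdot x|\le C|x|^{4/3}\quad\text{in }B_1.
\end{equation}
By \eqref{eq:lip}, scaling and Rademacher's theorem, such an estimate then holds at almost every center, and the theorem follows.

Let $a=0$, $V_\theta=V_{(b,\theta),q}$ and $w_\theta=v-V_\theta$. By \eqref{eq:V}, $w_\theta/b$ is within $C/b$ of $-U_{(1,\theta)}$ in the Lipschitz norm. We can therefore fix an absolute constant $b$ such that every $w_\theta$ is $1$-alternating, with caps centered at $A_{1,2}=\pm e_\theta^\perp$ and $B_{1,2}=\pm e_\theta$.

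Suppose that $w_\theta(x)>0$ for all $\theta$, and let
\[
I^\pm=\{\theta\in\R\colon x\text{ is joined to }\pm e_\theta^\perp\text{ in }\{w_\theta>0\}\}.
\]
These sets are open. They cover $\R$ by \eqref{eq:join}, and they are disjoint by Lemma \ref{lem:saddle}. But $w_{\theta+\pi}=w_\theta$, so $I^-=I^++\pi$, and both are nonempty. This contradicts the connectedness of $\R$. The same argument applies to negative values. Hence
\[
\min_\theta V_\theta(x)\le v(x)\le\max_\theta V_\theta(x),
\]
and \eqref{eq:point} follows from \eqref{eq:V}.
\end{proof}

We record a rough consequence that will be our starting point for variable $f$. Let $\kappa_0=1/440$.

\begin{corollary}\label{cor:rough}
Under the assumptions of Lemma \ref{lem:stab},
\[
\|u\|_{C^{1,1/43}(B_{3/4})}\le C\qquad\text{and}\qquad |Du-Dv|\le C\eta^{\kappa_0}\ \text{ in }B_{1/2}.
\]
\end{corollary}

\begin{proof}
Let $x_0\in B_{4/5}$ and let $R$ be small. By \eqref{eq:lip}, the function $u_R(x)=(u(x_0+Rx)-u(x_0))/(CR)$ satisfies $|u_R|\le1$ and $|\Di u_R|\le R$ in $B_1$. By Lemma \ref{lem:stab} and Theorem \ref{thm:harm}, it is within $C(R^{1/10}+s^{4/3})$ of an affine function on $B_s$, $s\le1/2$. Take $s=R^{3/40}$ and $r=sR$. Then $u$ is within $Cr^{44/43}$ of an affine function on $B_r(x_0)$, which gives the first estimate. It applies also to $v$, and the second estimate follows from Lemma \ref{lem:stab} by interpolation.
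\end{proof}

\section{Optimal regularity results}

\begin{theorem}\label{thm:main}
Let $f$ be bounded and continuous in $B_1\subset\R^2$, and let $u$ be a bounded viscosity solution of $\Di u=f$.
\begin{enumerate}
\item For every $0<\alpha<1/3$,
\[
\|Du\|_{C^{0,\alpha}(B_{1/2})}\le C(\alpha)\Big(\osc_{B_1}u+\|f\|_{L^\infty(B_1)}^{1/3}\Big).
\]
\item If $f\in C^{0,\beta}(B_1)$ with $0<\beta\le1$, then \eqref{eq:intro} holds.
\end{enumerate}
\end{theorem}

We prove both parts at once. In case (1) we may assume $\alpha\ge1/4$, and we put $\beta=0$ and $C^{0,0}=L^\infty$. In case (2) we put $\alpha=1/3$. By Corollary \ref{cor:rough} we already know that $u\in C^1$. We first treat the scales at which the gradient is comparable to its oscillation, and then the scales at which it is larger.

\subsection{Estimates near critical points}

For $x\ne0$, let $K_b(x)$ be the convex hull of the curve $\theta\mapsto DU_{(b,\theta)}(x)$. These sets depend also on $a$. We write $U_{(b,0)}=r^{4/3}P(\vartheta)$ in polar coordinates, and we call
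\[
J=\partial_\vartheta U_z=-\partial_\theta U_z
\]
the angular derivative of $U_z$.

\begin{lemma}\label{lem:K}
If $a_0$ is small enough, the following hold.
\begin{enumerate}
\item The curve above is the boundary of $K_b(x)$, and
\[
B_{cb|x|^{1/3}}\subset K_b(x)\subset B_{Cb|x|^{1/3}}.
\]
\item If $1/2\le b'<b$, then $K_{b'}(x)+B_{c(b-b')|x|^{1/3}}\subset K_b(x)$.
\item Let $x$ lie off the axes of $U_z$. The unit tangent at $x$ to the level curve of $J$, oriented so that $U_z$ increases, is the outer normal of $K_b(x)$ at $DU_z(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the polar frame at $x$, the curve is $|x|^{1/3}(\frac43P,P')$. The function $P$ is even and $\pi$-periodic. On $(0,\pi/2)$ it decreases from a positive to a negative value, and
\begin{equation}\label{eq:P}
-P'=\tfrac43\phi(1)(\sin\vartheta\cos\vartheta)^{1/3}\big(b\sin^{2/3}\vartheta+\tilde b\cos^{2/3}\vartheta\big).
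\end{equation}
The last factor is concave, so $|P'|$ is log-concave. Since $d|P'|/dP=-(\log|P'|)'$, it follows that $|P'|$ is a concave function of $P$. Thus the curve is convex and surrounds the origin. As $|DU_z(x)|$ is comparable to $b|x|^{1/3}$, we obtain (1).

For (2), put $t=b'/b$. The second coefficients satisfy $(\tilde b')^3-(t\tilde b)^3=-(1-t^3)a$, and hence
\[
|DU_{(b',\theta)}(x)-tDU_{(b,\theta)}(x)|\le C(1-t)a_0|x|^{1/3}.
\]
On the other hand, $K_b=tK_b+(1-t)K_b$. So (2) follows from (1) when $a_0$ is small.

Finally, the tangent vector of the curve is $\partial_\theta DU_z(x)=-DJ(x)\ne0$. This gives (3), the orientation being determined by $0\in\operatorname{int}K_b(x)$.
\end{proof}

The following lemma plays the role of the Schwarz lemma for the gradient.

\begin{lemma}\label{lem:schwarz}
There is $\eps_0>0$ with the following property. Let $0<\eps\le\eps_0$, $|a|\le a_0$, and $\Di v=a$ in $B_{2/\eps}$. If $|Dv(0)|\le\eps^2$ and
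\[
Dv(x)\in K_{1-2\eps}(x)\quad\text{for }2\le|x|\le1/\eps,
\]
then $Dv(x)\in K_{1-\eps}(x)$ for $|x|=1$.
\end{lemma}

\begin{proof}
We may assume $v(0)=0$, and we write $q=Dv(0)$. By \eqref{eq:lip} in $B_4$, we have $|Dv|\le C$ in $\ol B_2$. Suppose that $|\hat x|=1$ and $p=Dv(\hat x)\notin K_{1-\eps}(\hat x)$. By Lemma \ref{lem:K}, $c\le|p|\le C$ and $p=DU_{z_0}(\hat x)$ for some $z_0=(b_0,\theta_0)$ with $1-\eps<b_0\le C$.

\emph{Step 1. An Aronsson function that matches both gradients.}
The equation $DV_{z,q}(\hat x)=p$ is equivalent to $X_z(p)-X_z(q)=\hat x$. A direct computation gives
\[
|\det D_zX_z(p)|=9b^2\Big(\frac{(p\cdot e_\theta)^2}{3b^3}+\frac{(p\cdot e_\theta^\perp)^2}{3\tilde b^3}\Big)^3 .
\]
All parameters range in a compact set, so the implicit function theorem applies uniformly. For small $\eps_0$ there is a solution $z_*=(b_*,\theta_*)$ with $|z_*-z_0|\le C|q|^3$, and in particular $b_*\ge1-\frac32\eps$. Moreover, for $p'$ near $p$ there is $z(p')$, continuous in $p'$, with $z(p)=z_*$ and $DV_{z(p'),q}(\hat x)=p'$.

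Put $w_z=v-V_{z,q}$ and $\Xi(z)=w_z(\hat x)$. The function $\Xi$ is $C^1$, and $D\Xi(z_*)\ne0$. Indeed, $\partial_\theta U_z(\hat x)$ vanishes only if $\hat x$ is on an axis, and there $\partial_bU_z(\hat x)\ne0$. By continuity and compactness, $D_zV_{z,q}(\hat x)\neq0$ also for small $q$.

\emph{Step 2. An alternating domain.}
Let $J$ be the angular derivative of $U_{z_*}$, let $R=1/\eps$, and set
\[
D=\Big\{x\in\ol B_R\colon |J(x)|\le\max_{\partial B_2}|J|\Big\}.
\]
By \eqref{eq:P}, $D$ is a cross-shaped Jordan domain containing $B_2$. Its boundary consists of four level arcs of $J$ and four caps on $\partial B_R$. There is one level arc in each quadrant, and it touches $\partial B_2$. The caps surround the axes and have length at most $CR^{-3}$.

Orient the level arcs so that $U_{z_*}$ increases. By parts (2) and (3) of Lemma \ref{lem:K} and by \eqref{eq:V}, the derivative of $-w_{z_*}$ along them is at least
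\[
c\eps|x|^{1/3}-C|q|\ge c'\eps|x|^{1/3}.
\]
Since $|w_{z_*}|\le C$ on $\ol B_2$, integration gives $|w_{z_*}|\ge c\eps R^{4/3}-C$ on the caps, with alternating signs. As $\eps R^{4/3}=\eps^{-1/3}$ is large, $w_{z_*}$ is $\ell$-alternating with $\ell>|\Xi(z_*)|$.

\emph{Step 3. The winding number.}
Choose an open neighborhood $Z$ of $z_*$ on which $w_z$ is $\ell$-alternating and $|\Xi|<\ell$. Since $D\Xi(z_*)\ne0$, we can arrange that the sets $Z^\pm=\{z\in Z\colon\pm\Xi>0\}$ are connected or empty, and that every zero of $\Xi$ in $Z$ lies in the closure of both.

For $z\in Z^+$, the point $\hat x$ is joined in $\{w_z>0\}$ to exactly one of $A_1,A_2$, by \eqref{eq:join} and Lemma \ref{lem:saddle}. This point is locally constant in $z$, so it is the same point $A$ for all $z\in Z^+$. In the same way, $Z^-$ determines $B\in\{B_1,B_2\}$. If one of the sets is empty, we choose the corresponding point arbitrarily.

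For $\tau\in S^1$ and a small $\rho>0$, let $z_\tau=z(p-\rho\tau)\in Z$, so that $Dw_{z_\tau}(\hat x)=\rho\tau$. Let $x_\tau^\pm=\hat x\pm r\tau$, with $r$ so small that $\tau\cdot Dw_{z_\tau}>0$ on the segment $[x_\tau^-,x_\tau^+]$ for all $\tau$. By \eqref{eq:join}, $x_\tau^+$ is joined to some $A_i$ in $\{w_{z_\tau}>\Xi(z_\tau)\}$.

We claim that $A_i=A$ if $\Xi(z_\tau)\ge0$. Indeed, for $z\in Z^+$ close enough to $z_\tau$, the function $w_z$ is positive both on this path and on the segment $[\hat x,x_\tau^+]$. Thus $\hat x$ is joined to $A_i$ in $\{w_z>0\}$. Similarly, if $\Xi(z_\tau)\le0$, then $x_\tau^-$ is joined to $B$ in $\{w_{z_\tau}<\Xi(z_\tau)\}$.

Lemma \ref{lem:twist} therefore applies to the functions $w_{z_\tau}-\Xi(z_\tau)$. This is impossible, because $x_\tau^+-x_\tau^-=2r\tau$.
\end{proof}

\begin{proposition}\label{prop:crit}
Let $u$ solve \eqref{eq:main} in $B_1$, with $|Du|\le1/2$ and $\|f\|_{C^{0,\beta}}\le a_0$. If $0<r_0\le1/2$ and $|Du(0)|\le r_0^\alpha$, then
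\[
|Du(x)|\le C|x|^\alpha\quad\text{for }r_0\le|x|\le1/2.
\]
\end{proposition}

\begin{proof}
If $\alpha<1/3$, let $\Gamma(r)=r^{\alpha-1/3}$ and $\eps(r)=\eps_1$. If $\alpha=1/3$, let $\kappa=\beta\kappa_0/4$ and
\[
\Gamma(r)=2-r^\kappa+(r_0/r)^\kappa,\qquad \eps(r)=\eps_1\big(r^\kappa+(r_0/r)^\kappa\big).
\]
In both cases $\Gamma$ is decreasing and $1\le\Gamma(r)\le3r^{\alpha-1/3}$ on $[r_0,1]$. If $\eps_1=\eps_1(\alpha,\beta)$ is small, then also
\begin{equation}\label{eq:Gamma}
\Gamma(2r)\le(1-3\eps(r))\Gamma(r)\quad\text{for } r_0\le r\le1/2.
\end{equation}

Take $a=f(0)$, and let $b(r)$ be the least $b\ge1$ such that $Du(x)\in K_b(x)$ whenever $|x|=r$. By Lemma \ref{lem:K}, this is a continuous function of $r$, and it suffices to bound
\[
M=\max_{r_0\le r\le1/2}\frac{b(r)}{\Gamma(r)}.
\]
Suppose that $M$ is large and is attained at $r$. Write $\eps=\eps(r)$ and $\Lambda=b(r)\ge M$. Since $b(r)\le Cr^{-1/3}$, the radius $r$ is small, and so $4r/\eps\le1/2$.

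The function $\tilde u(x)=u(rx)/(\Lambda r^{4/3})$ has right-hand side $\tilde f(x)=f(rx)/\Lambda^3$. From now on the sets $K_b$ refer to the constant $\tilde f(0)$. By \eqref{eq:Gamma},
\[
D\tilde u(x)\in K_{1-3\eps}(x)\quad\text{for }2\le|x|\le4/\eps,
\]
while $D\tilde u(\hat x)\in\partial K_1(\hat x)$ for some $|\hat x|=1$. Moreover, $|D\tilde u(0)|\le(r_0/r)^\alpha/M\le C\eps^2/M$.

By \eqref{eq:lip}, the oscillation of $\tilde u$ in $B_{4/\eps}$ is at most $C\eps^{-4/3}$. In the same ball, $|\tilde f-\tilde f(0)|\le CM^{-3}(r/\eps)^\beta$. Let $\Di v=\tilde f(0)$ in $B_{4/\eps}$, with $v=\tilde u$ on the boundary. After scaling, Corollary \ref{cor:rough} gives
\[
|D\tilde u-Dv|\le C\eps^{-1/3}\big(M^{-3}(r/\eps)^\beta\big)^{\kappa_0}\le CM^{-3\kappa_0}\eps^2\quad\text{in }B_{2/\eps}.
\]
For $\alpha=1/3$ we used here that $r^{\beta\kappa_0}\le(\eps/\eps_1)^4$, and for $\alpha<1/3$ that $\eps$ is a constant.

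If $M$ is large enough, then by Lemma \ref{lem:K}(2) the function $v$ satisfies the assumptions of Lemma \ref{lem:schwarz}. Thus $Dv(\hat x)\in K_{1-\eps}(\hat x)$, and hence $D\tilde u(\hat x)\in K_{1-\eps/2}(\hat x)$. This contradicts the choice of $\hat x$.
\end{proof}

\subsection{Estimates away from critical points}

We use the mixed differences
\[
\F(x,h,k)=u(x+h+k)-u(x+h)-u(x+k)+u(x).
\]
For $u\in C^1$, repeated halving of the increment gives
\begin{equation}\label{eq:tele}
u(y+k)-u(y)-Du(y)\cdot k=\sum_{j\ge1}2^{j-1}\F(y,2^{-j}k,2^{-j}k).
\end{equation}
We first show that these differences are smaller in the direction of the gradient.

\begin{lemma}\label{lem:long}
Let $u\in C^1(B_{3t}(y))$ satisfy $|\Di u|\le1$, $|Du(y)|\ge1/2$ and $|Du-Du(y)|\le\omega\le1/4$. If $e=Du(y)/|Du(y)|$, then
\[
|\F(y,te,te)|\le C(t\omega^2+t^2).
\]
\end{lemma}

\begin{proof}
Write points as $y+(t+s)e+s'e^\perp$ with $|s|,|s'|\le t$. Suppose that $m=-\frac12\F(y,te,te)>t\omega^2$; the opposite sign is symmetric. Let $l(s)$ be the affine function that agrees with $u$ at $s=\pm t$, $s'=0$, and set
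\[
\psi=l(s)+\frac m{2t^2}(t^2-s^2)+\frac{s'^2}t .
\]
Then $u-\psi=m/2$ at the center of the square. Since $|u_{s'}|\le\omega$, we have $u-\psi\le t\omega^2/4$ on the sides $s=\pm t$, and $u-\psi$ increases inwards on the other two sides. So the maximum is interior. There $|\psi_s|\ge1/4$ and $|\psi_{s'}|\le\omega$, and therefore
\[
-1\le\Di\psi\le-\frac m{16t^2}+\frac{2\omega^2}t .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:flat}
Let $u\in C^1(\ol B_3)$ solve \eqref{eq:main}, with $\|f\|_{C^{0,\beta}}\le1$, $\frac12\le|Du|\le2$ and $|Du(x)-Du(y)|\le|x-y|^{1/43}$. Then $\|Du\|_{C^{0,\alpha}(B_{1/2})}\le C$.
\end{proposition}

\begin{proof}
Put $\sigma=1/50$. Choose $0<\nu\le\sigma/6$ with $3\alpha-1+2\nu\le\beta$, and let $\gamma=\nu\sigma/4$. For $0<t\le1$ and a parameter $\lambda>0$, define
\[
G(t)=\lambda t^{3\sigma}+\begin{cases}t^{3\alpha},&\alpha<1/3,\\ t(2-t^\gamma),&\alpha=1/3,\end{cases}\qquad g=G^{1/3}.
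\]
With a constant $c$ independent of $\lambda$,
\begin{equation}\label{eq:g}
g\ge t^\alpha,\qquad \sigma\le\frac{tg'}g\le\frac13,\qquad ct^\gamma G\le-t^2G''\le G.
\end{equation}
Let $d(x)=1-|x|^2$, $\Phi(h,k)=(|k|+|h|^{1+\nu})g(|h|)$, and
\[
M=\sup\Big\{\frac{d(x)|\F(x,h,k)|}{\Phi(h,k)}\colon |x|\le1,\ 0<|h|\le1,\ |k|\le1\Big\}.
\]
Since $|\F|\le|k||h|^{1/43}$ and $\sigma<1/43$, the supremum is finite and attained. Apply \eqref{eq:tele} at $y$ and $y'$ with $|k|=|y-y'|\le1$, and subtract. By \eqref{eq:g} we obtain
\begin{equation}\label{eq:self}
|Du(y)-Du(y')|\le\frac{CM}{\min\{d(y),d(y')\}}\,g(|y-y'|)\quad\text{for }y,y'\in B_1.
\end{equation}
It is therefore enough to bound $M$ independently of $\lambda$ and let $\lambda\to0$.

Suppose that $M$ is large and is attained at $(x,h,k)$. Changing the signs of $u$ and $f$ if necessary, we may assume $\F>0$ there. We abbreviate
\[
H=|h|,\quad K=|k|,\quad d=d(x),\quad \Lambda=M/d,\quad \delta=\Lambda g(H),
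\]
and we write $\hat h=h/H$, $\hat k=k/K$. Let $p_0,p_1,p_2,p_3$ be the gradients of $u$ at $x_0=x$, $x_1=x+h$, $x_2=x+k$, $x_3=x+h+k$.

\emph{Step 1. The size of the parallelogram.}
From $\Lambda KH^\alpha\le\F\le\min\{KH^\sigma,HK^\sigma\}$ we get
\begin{equation}\label{eq:size}
d\ge MH^{1/3},\qquad K\le H^{2/3},\qquad\text{and also}\qquad \delta d\ge MH^{1/3}.
\end{equation}
Thus $H$ is small and the maximum is interior. By \eqref{eq:self}, $Du$ has the modulus of continuity $\omega(t)=C\Lambda g(t)$ in $B_{H^{1/3}}(x)$. Hence $\Lambda Kg(H)\le\F\le H\omega(K)$, and \eqref{eq:g} yields $K\le CH$.

Let $\Psi(x,h,k)=M\Phi(h,k)/d(x)$. Then $\F-\Psi$ has a local maximum equal to zero. The first order conditions read
\begin{equation}\label{eq:first}
p_3-p_2=\delta\hat k,\qquad p_3-p_1=\Lambda D_h\Phi,\qquad p_3-p_2-p_1+p_0=E:=D_x\Psi .
\end{equation}
In particular $\delta\le H^\sigma$. Furthermore,
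\[
\delta H^{1+\nu}=\F-k\cdot(p_3-p_2)\le2K\omega(K).
\]
If $K\le H$, then by \eqref{eq:g} this implies $H^\nu\le C(K/H)^{1+\sigma}$. So in any case
\begin{equation}\label{eq:thin}
H^{1+\nu}\le CH^{2\gamma}K .
\end{equation}
Consequently
\[
p_3-p_1=\Lambda Kg'(H)\big(1+O(H^{2\gamma})\big)\hat h,\qquad |E|\le C\delta K/d,
\]
and $|p_3-p_1|$ is comparable to $\delta K/H\ge c\delta H^\nu$.

\emph{Step 2. The parallelogram is almost degenerate.}
Let $T=H^{1-\sigma/2}$, so that $\omega(T)\le C\delta H^{-\sigma/6}$. Write $e_i=p_i/|p_i|$. By Lemma \ref{lem:long}, \eqref{eq:tele} and \eqref{eq:g},
\[
\Big|\frac{u(x_i+Te_i)-u(x_i)}T-|p_i|\Big|\le C(\omega(T)^2+T).
\]
We have $|e_i-e_j|\le C\omega(T)$ and $p_i\cdot(e_j-e_i)=O(\omega(T)^2)$. Therefore the four difference quotients above differ from each other by at most $C(\omega(T)H/T+\omega(T)^2)$. Since $H^{1/3}\le\delta\le H^\sigma$, we conclude that
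\[
\big||p_i|-|p_j|\big|\le C\delta H^{\sigma/3}.
\]
Together with \eqref{eq:first}, this gives $|\hat k\cdot p_3|\le CH^{\sigma/3}$ and $|\hat h\cdot p_3|\le CH^{\sigma/3-\nu}$. As we are in the plane, the angle $\chi$ between $h$ and $k$ satisfies
\begin{equation}\label{eq:angle}
\sin^2\chi\le CH^{\sigma/3},\qquad\text{and also}\qquad |\det(p_2,p_3)|\ge\delta/4 .
\end{equation}

\emph{Step 3. The equation.}
Let $(s_0,s_1,s_2,s_3)=(1,-1,-1,1)$ and $\xi_0=\xi_1=1$. By \eqref{eq:angle} there are unique $\xi_2,\xi_3$ with $\sum s_i\xi_ip_i=0$, and they satisfy
\[
|\xi_i-1|\le C|E|/\delta\le CK/d\le CH^{2/3}.
\]
If the points $x_i$ move with the constant velocities $\xi_ip_i$, they remain the vertices of a parallelogram. Let $\ddot\Psi$ be the second derivative of $\Psi$ along this motion. We claim that
\begin{equation}\label{eq:second}
\ddot\Psi\ge\sum s_i\xi_i^2f(x_i)\ge-C(H^\beta+H^{2/3}).
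\end{equation}
To see this, maximize
\[
\sum s_iu(y_i)-\Psi(y_0,y_1-y_0,y_2-y_0)-j\Big|\sum s_iy_i\Big|^2-\sum|y_i-x_i|^4
\]
near $(x_0,\dots,x_3)$. The maximum points $y_i^j$ converge to $x_i$ as $j\to\infty$. By \eqref{eq:angle} we can choose $\xi^j\to\xi$ with $\sum s_i\xi_i^jDu(y_i^j)=0$. Apply the theorem on sums \cite[Theorem 3.2]{CIL}, and evaluate its matrix inequality on the vector $(\xi_i^jDu(y_i^j))_i$. The Hessian of the term with $j$ annihilates this vector. The viscosity inequalities and a passage to the limit give \eqref{eq:second}.

\emph{Step 4. Conclusion.}
Along the motion, $\dot x=p_0$, and by \eqref{eq:first},
\[
\dot h=(p_3-p_2)-E,\qquad \dot k=(p_3-p_1)-E+(\xi_2-1)p_2 .
\]
By \eqref{eq:size}, $H/(\delta d)\le H^{2/3}$. Hence, up to relative errors $O(H^{2\gamma})$,
\[
\dot h=\Lambda g(H)\hat k,\qquad \dot k=\Lambda Kg'(H)\hat h .
\]
Put $S=\delta^3K/H^2$. The blocks $hh$, $hk$ and $kk$ of $\Lambda D^2\Phi$ have sizes $O(\delta K/H^2)$, $O(\delta/H)$ and $O(\delta/K)$, so each contributes $O(S)$ to $\ddot\Psi$. Thus the errors in $\dot h$ and $\dot k$ contribute $O(H^{2\gamma}S)$. So does the term $|h|^{1+\nu}g(|h|)$, by \eqref{eq:thin}. The terms in which a derivative falls on $d(x)$ are $O(SH/(\delta d))$.

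What remains is the second derivative of $\Lambda|k|g(|h|)$. Since $G''=3g^2g''+6gg'^2$, we find
\[
\ddot\Psi=\Lambda^3K\Big[\frac{G''}3\cos^2\chi+\Big(\frac{g^2g'}H+gg'^2\Big)\sin^2\chi\Big]+O(H^{2\gamma}S),
\]
where $g$, $G$ and their derivatives are evaluated at $H$. By \eqref{eq:g}, \eqref{eq:angle} and \eqref{eq:thin}, for small $H$,
\[
\ddot\Psi\le-cH^\gamma S\le-cM^3H^{3\alpha-1+\nu+\gamma}.
\]
The last exponent is at most $\min\{\beta,2/3\}$. This contradicts \eqref{eq:second} if $M$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:lip}, translation and scaling, we may assume that $|Du|\le1/2$ and $\|f\|_{C^{0,\beta}}\le a_0$ in $B_1$. It then suffices to prove
\begin{equation}\label{eq:goal}
|Du(x)-Du(0)|\le C|x|^\alpha\quad\text{for }|x|\le1/2.
\end{equation}
If $Du(0)=0$, we let $r_0\to0$ in Proposition \ref{prop:crit}. Otherwise we take $r_0=|Du(0)|^{1/\alpha}$, and the same proposition gives \eqref{eq:goal} for $|x|\ge r_0$.

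The function $\tilde u(x)=u(r_0x)/r_0^{1+\alpha}$ has $|D\tilde u(0)|=1$ and right-hand side $r_0^{1-3\alpha}f(r_0x)$. By Proposition \ref{prop:crit} and \eqref{eq:lip}, its oscillation in $B_1$ is at most $C$. Corollary \ref{cor:rough} gives $\rho\ge c$ such that $\tilde u(\rho x)/\rho$ satisfies the assumptions of Proposition \ref{prop:flat}. This proves \eqref{eq:goal} for $|x|<\rho r_0/2$.

In the remaining range, $|x|$ is comparable to $r_0$, and $|Du(x)|\le Cr_0^\alpha$ by \eqref{eq:lip} in $B_{r_0}$ if $|x|\le r_0/2$. For $r_0/2\le|x|\le r_0$ the same bound follows from \eqref{eq:lip} in $B_{2r_0}$, since $r_0\le1/8$.
\end{proof}

\subsection{Failure of the endpoint}

The H\"older assumption in Theorem \ref{thm:main}(2) cannot be replaced by continuity.

\begin{example}\label{ex:fail}{\rm
Let $s=|x_1|^{4/3}$, $t=|x_2|^{4/3}$ and $L=\log(1/(s+t))$. In a small ball about the origin, define
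\[
u(x)=W(s,t)=(s-t)L^{1/4},\qquad u(0)=0.
\]
Off the axes, $\Di u=f$, where
\[
f=\tfrac{64}{81}\Big[W_s^3+W_t^3+4\big(sW_s^2W_{ss}+2\sqrt{st}\,W_sW_tW_{st}+tW_t^2W_{tt}\big)\Big].
\]
We have $W_s=L^{1/4}+O(L^{-3/4})$, $W_t=-L^{1/4}+O(L^{-3/4})$ and $(s+t)D^2W=O(L^{-3/4})$. Hence $f=O(L^{-1/4})$, and $f$ is continuous in the whole ball if we set $f(0)=0$.

At a point with $x_1=0\ne x_2$, no test function touches $u$ from above, because $W_s>0$. One that touches from below satisfies
\[
\Di\psi\le u_2^2u_{22}=f-\tfrac{64}{81}W_s^3\le f .
\]
The other axis is symmetric, and there are no test functions at the origin. Thus $u$ is a viscosity solution of \eqref{eq:main}. However, $Du(0)=0$ and $u_1(x_1,0)/x_1^{1/3}\to\infty$ as $x_1\downarrow0$. By adding dummy variables we obtain the same failure in every dimension $n\ge2$.}
\end{example}

\section{An application: equations of tug-of-war games}

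Tug-of-war with running payoff $f$ leads to the normalized equation $-|Du|^{-2}\Di u=f$, see \cite{PSSW}. Its viscosity solutions are locally Lipschitz \cite{AS}, and they satisfy $\Di u=-f|Du|^2$. When $f$ changes sign, the Dirichlet problem may have several solutions \cite{PSSW}. Our proofs never approximate $f$ by anything but constants, and so the following result covers all of them.

\begin{theorem}\label{thm:app}
Let $\Om\subset\R^2$ be open, and let $F$ be locally H\"older continuous on $\Om\times\R\times\R^2$. Then every locally Lipschitz viscosity solution of
\[
\Di u=F(x,u,Du)
\]
belongs to $C^{1,1/3}_{\rm loc}(\Om)$. In particular, this holds for the normalized equation with a locally H\"older continuous running payoff.
\end{theorem}

\begin{proof}
At a touching point, the gradient of a test function is bounded by the local Lipschitz constant of $u$. Hence $|\Di u|$ is locally bounded in the viscosity sense, and $u\in C^{1,1/43}_{\rm loc}(\Om)$ by Corollary \ref{cor:rough}. It follows that $u$ solves \eqref{eq:main} with the locally H\"older continuous right-hand side $F(x,u(x),Du(x))$, and Theorem \ref{thm:main}(2) applies.
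\end{proof}

\begin{thebibliography}{99}

\bibitem{ART} D.~J. Ara\'ujo, G. Ricarte and E.~V. Teixeira, \emph{Geometric gradient estimates for solutions to degenerate elliptic equations}, Calc. Var. Partial Differential Equations 53 (2015).

\bibitem{ATU} D.~J. Ara\'ujo, E.~V. Teixeira and J.~M. Urbano, \emph{Towards the $C^{p'}$-regularity conjecture in higher dimensions}, Int. Math. Res. Not. IMRN (2018).

\bibitem{AS} S.~N. Armstrong and C.~K. Smart, \emph{A finite difference approach to the infinity Laplace equation and tug-of-war games}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem{A1} G. Aronsson, \emph{Extension of functions satisfying Lipschitz conditions}, Ark. Mat. 6 (1967).

\bibitem{A2} G. Aronsson, \emph{On certain singular solutions of the partial differential equation $u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$}, Manuscripta Math. 47 (1984).

\bibitem{B} K.~K. Brustad, \emph{Infinity-harmonic functions in the plane: Regularity by injectivity}, arXiv:2606.08257.

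\bibitem{CIL} M.~G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{ESa} L.~C. Evans and O. Savin, \emph{$C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions}, Calc. Var. Partial Differential Equations 32 (2008).

\bibitem{ESm} L.~C. Evans and C.~K. Smart, \emph{Everywhere differentiability of infinity harmonic functions}, Calc. Var. Partial Differential Equations 42 (2011).

\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990).

\bibitem{J} R. Jensen, \emph{Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient}, Arch. Rational Mech. Anal. 123 (1993).

\bibitem{JPR} P. Juutinen, M. Parviainen and J.~D. Rossi, \emph{Discontinuous gradient constraints and the infinity Laplacian}, arXiv:1201.5199.

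\bibitem{KZZ} H. Koch, Y.~R.-Y. Zhang and Y. Zhou, \emph{Some sharp Sobolev regularity for inhomogeneous infinity Laplace equation in plane}, J. Math. Pures Appl. 132 (2019).

\bibitem{L} E. Lindgren, \emph{On the regularity of solutions of the inhomogeneous infinity Laplace equation}, Proc. Amer. Math. Soc. 142 (2014).

\bibitem{LW} G. Lu and P. Wang, \emph{Inhomogeneous infinity Laplace equation}, Adv. Math. 217 (2008).

\bibitem{O} OpenAI, \emph{Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions}, preprint, October 2026, github.com/openai/math.

\bibitem{PSSW} Y. Peres, O. Schramm, S. Sheffield and D.~B. Wilson, \emph{Tug-of-war and the infinity Laplacian}, J. Amer. Math. Soc. 22 (2009).

\bibitem{R} T. Rad\'o, \emph{On the problem of Plateau}, Springer, Berlin, 1933.

\bibitem{S} O. Savin, \emph{$C^1$ regularity for infinity harmonic functions in two dimensions}, Arch. Ration. Mech. Anal. 176 (2005).

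\bibitem{WJ} J. Wang and F. Jiang, \emph{Regularity for degenerate or singular fully nonlinear elliptic equations with Hamiltonian terms and applications}, arXiv:2606.11607.

\bibitem{X} K. Xu, \emph{Infinity-harmonic functions and inverse mean curvature flow clusters}, arXiv:2607.06698.

\end{thebibliography}

\end{document}
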